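\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\mm}{\mathsf m}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\dd}{\, \mathrm{d}}
\numberwithin{equation}{section}

\title[Sharp generation of Gaussian tails]{Sharp generation of Gaussian tails for the Boltzmann equation with hard potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the spatially inhomogeneous Boltzmann equation without cutoff, with mass density bounded above and below and with energy and entropy densities bounded above. When $\gamma+2s\geq 2$, we prove that solutions immediately fall below a Maxwellian, whose inverse temperature for small $t$ is of order $t^{2/\gamma}|\log t|^{(\gamma+2s-2)/\gamma}$. For the remaining $\gamma>0$, the generated bound is $\exp(-c(t|v|^\gamma)^{1/(1-s)})$. Both rates are optimal, including the logarithm: matching lower bounds hold whenever the initial data have a polynomial tail. No pointwise decay of the solution is assumed. We ask instead that its total energy not increase, which is also necessary. This strengthens the polynomial decay estimates of Cameron--Snelson and, for hard potentials, of Imbert--Mouhot--Silvestre.
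\end{abstract}

\maketitle

\section{Introduction}

The density $f:(0,T)\times\T^d\times\R^d\to[0,\infty)$ of a dilute gas in a periodic box, with $d\geq 2$ and $T\in(0,\infty]$, evolves by the Boltzmann equation
\begin{equation}\label{e:boltzmann}
\partial_t f+v\cdot\nabla_x f=Q(f,f).
\end{equation}
The collision operator acts on the velocity variable by
\[
Q(f,u)(v)=\int_{\R^d}\int_{\mathbb S^{d-1}}\big(f(v_*')u(v')-f(v_*)u(v)\big)\,|v-v_*|^\gamma\, b(\cos\theta)\dd\sigma\dd v_*,
\]
where
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma,\qquad \cos\theta=\frac{v-v_*}{|v-v_*|}\cdot\sigma .
\]
We work with hard potentials without cutoff:
\[
\gamma>0,\qquad b(\cos\theta)\approx(\sin(\theta/2))^{-(d-1)-2s},\qquad s\in(0,1).
\]

This article determines how fast $f$ decays in $v$ at positive times, when nothing is known about the tail of the initial data and the hydrodynamic quantities satisfy, for all $(t,x)$,
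\begin{equation}\label{e:hydro}
0<m_0\leq\int_{\R^d}f\dd v\leq M_0,\qquad \int_{\R^d}f|v|^2\dd v\leq E_0,\qquad\int_{\R^d}f\log f\dd v\leq H_0 .
\end{equation}
Decay estimates are a key step in the conditional regularity theory built on \eqref{e:hydro}, see \cite{ISglobal}. The following results are known.
\begin{itemize}
\item Silvestre \cite{Silvestre} obtained a bound in $L^\infty$ for positive times.
\item Imbert--Mouhot--Silvestre \cite{IMSdecay} showed that polynomial decay of every order is generated if $\gamma>0$ and $\gamma+2s\leq2$. Their solutions are assumed, qualitatively, to decay faster than any polynomial.
\item Cameron--Snelson \cite{CS} treated $\gamma\in(0,2)$ with $\gamma+2s>2$. For large $q$ and $t\leq1$ they proved
\begin{equation}\label{e:CS}
f(t,x,v)\leq C_q\,t^{-q/\gamma-d/2s}(1+|v|)^{-q},
\end{equation}
assuming that $|v|^qf\to0$ uniformly as $|v|\to\infty$ and that $t^{(\gamma+2s)/\gamma}\int f|v|^{\gamma+2s}\dd v$ is bounded. Their constant grows like $e^{Cq^2}$.
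\item Imbert--Loher \cite{IL} worked with weak solutions in a domain, without a priori decay, and generated decay of order up to $d+1$. They list as open both Gaussian upper bounds and the generation of arbitrary decay without an a priori assumption.
\end{itemize}

Write $\br v=(1+|v|^2)^{1/2}$ and
\[
K(t,x)=\int_{\R^d}f(t,x,v)\br v^{\gamma+2s}\dd v .
\]
By a \emph{classical solution} we mean a nonnegative $f\in C^1$, with $D_v^2f$ continuous, such that
\begin{itemize}
\item for every compact $I\subset(0,T)$, $f$ is bounded on $I\times\T^d\times\R^d$ and $K\in L^1(I\times\T^d)$;
\item $K$ is finite and \eqref{e:boltzmann} holds at every point.
\end{itemize}
The conditions on $K$ give a meaning to $Q(f,f)$ and to its weak form. They follow from \eqref{e:hydro} if $\gamma+2s\leq2$. None of these qualitative bounds enters our estimates.

\begin{remark}
Constants depending only on $d,\gamma,s,b,m_0,M_0,E_0,H_0$ are called universal. Unless we say otherwise, $c$, $C$ and the constants implied by $\lesssim$, $\gtrsim$, $\approx$ are universal. In particular they never depend on the exponent $q$ of a barrier.
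\end{remark}

Define, for $t\in(0,1]$,
\begin{equation}\label{e:beta}
\rho=\min\Big\{2,\frac{\gamma}{1-s}\Big\},\qquad
\beta(t)=\begin{cases}t^{2/\gamma}\,\big(\log(e/t)\big)^{(\gamma+2s-2)/\gamma},&\gamma+2s\geq2,\\ t^{1/(1-s)},&\gamma+2s\leq2.\end{cases}
\end{equation}
Thus $\rho=2$ exactly when $\gamma+2s\geq2$. The main theorem is the following.

\begin{theorem}\label{t:main}
Let $\gamma>0$ and $s\in(0,1)$. Let $f$ be a classical solution satisfying \eqref{e:hydro}, and suppose that
\begin{equation}\label{e:energy}
t\mapsto\int_{\T^d}\int_{\R^d}f(t,x,v)|v|^2\dd v\dd x\quad\text{is nonincreasing on }(0,T).
\end{equation}
Then, with $\bar t=\min\{t,1\}$ and universal $c,C>0$,
\begin{equation}\label{e:main}
f(t,x,v)\leq C\,\bar t^{\,-d/2s}\exp\big(-c\,\beta(\bar t)\,|v|^\rho\big),\qquad(t,x,v)\in(0,T)\times\T^d\times\R^d .
\end{equation}
Conversely, a classical solution that satisfies \eqref{e:main} has constant total energy.
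\end{theorem}

The solutions considered in \cite{CS} conserve energy. For $\gamma+2s\geq2$ we have $\beta(t)\geq t^{2/\gamma}$, so \eqref{e:main} implies \eqref{e:CS} for all $q\geq1$ with $C_q=(Cq)^{q/2}$. Our second result shows that neither $\rho$ nor $\beta(t)$ can be improved.

\begin{theorem}\label{t:lower}
Let $f$ be as in Theorem \ref{t:main}. Suppose that $f(t)\to f_{\rm in}$ in $L^1_{\rm loc}(\T^d\times\R^d)$ as $t\to0$, and that $f_{\rm in}(x,v)\geq c_0\br v^{-m}$ for some $c_0,m>0$. Then for $t\in(0,T)$ with $t\leq1$,
\[
f(t,x,v)\geq c\,t^{C}\exp\big(-C\,\beta(t)\,|v|^\rho\big),\qquad (x,v)\in\T^d\times\R^d,
\]
where $c,C>0$ depend only on $c_0$, $m$ and universal constants.
\end{theorem}

For every such solution, $-|v|^{-\rho}\log f(t,x,v)$ is therefore comparable to $\beta(t)$ for large $|v|$, uniformly in $x$ and $t\leq 1$. Examples are given at the end of Section \ref{s:lower}. We do not identify the best constant in the exponential, nor the best power of $t$ in front of it. Weak solutions with increasing energy were constructed by Lu--Wennberg \cite{LW}. We do not decide whether classical ones exist; by Theorem \ref{t:main}, they would be the only classical solutions obeying \eqref{e:hydro} for which \eqref{e:main} fails.

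\subsection{Related work}

Exponential tails have mostly been studied for the space homogeneous equation. With cutoff, Bobylev \cite{Bobylev} propagated Gaussian moments, and Gamba--Panferov--Villani \cite{GPV} propagated pointwise Maxwellian bounds. Without cutoff, Gamba--Pavlovi\'c--Taskovi\'c \cite{GPT} deduced pointwise exponential bounds from exponential moments. The closest result is due to Fournier \cite{Fournier}, who proved for $d=3$ and $\gamma\in(0,1]$ that $\int f\exp(c\,t^{\rho/\gamma}|v|^\rho)\dd v$ is bounded for small $t$. The exponent $\rho$ in \eqref{e:beta} is the one he found, and he gave a heuristic argument for its optimality. His method relies on differential inequalities for moments, which are not available at a fixed $x$ in the presence of transport, and his rate does not contain the logarithm.

In the inhomogeneous case, Fern\'andez-Real--Ros-Oton--Weidner \cite{FRW} obtained polynomial decay and regularity with the entropy bound replaced by pressure and moment bounds. Propagation of polynomial decay under other conditions is proved in \cite{HST,GHS}. For the Landau equation with hard potentials, which formally corresponds to $s=1$, Gaussian upper bounds were obtained by Snelson \cite{Snelson}. Gaussian lower bounds for \eqref{e:boltzmann} with $\gamma+2s\in[0,2]$ are due to Imbert--Mouhot--Silvestre \cite{IMSlower}.

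\subsection{Proof strategy}

We first show, with no control on the constants, that $f$ decays faster than any polynomial at positive times. Condition \eqref{e:energy} and a truncated Povzner inequality, in the spirit of \cite{MW,Lu}, give moments of all orders integrated in $(t,x)$. A De Giorgi iteration (compare \cite{ISharnack}) turns them into pointwise decay.

The quantitative part is a barrier argument, as in \cite{IMSdecay,CS}. There, a barrier $|v|^{-q}$ touching $f$ produces a negative term of size $q^s|v|^\gamma$, and we use the same mechanism. The new point is the treatment of the errors. Our barriers have the form
\[
g(v)=N(R/|v|)^q\,e^{-\psi(|v|^2)},\qquad\psi\text{ concave},\quad\psi(0)=0 .
\]
Conservation of energy in a collision and the subadditivity of $\psi$ reduce all the errors to one moment of $f$ with weight $e^{\psi}$. The energy bound controls this moment on a large ball, and the inequality $f\leq g$ controls it outside. The energy bound leaves a factor $R^{-2}$ to spare, so we can afford $q\approx\log R$. Balancing $q^sR^\gamma$ against the time derivative $q/t$ then gives $R^\gamma\approx|\log t|^{1-s}/t$, and $\beta(t)\approx qR^{-\rho}$.

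For the lower bound, we show that $f$ stays above a power of $t$ on the same ball $B_R$. We then spread this bound by the iteration of \cite{PW,IMSlower}.

\subsection{Organization of the paper}
Section \ref{s:prelim} collects known facts about $Q$. Section \ref{s:rapid} proves qualitative decay, which permits the breakthrough argument of Section \ref{s:break}. The estimates at a crossing point are in Section \ref{s:Q}. Theorems \ref{t:main} and \ref{t:lower} are proved in Sections \ref{s:proof} and \ref{s:lower}.

\section{Preliminaries and known results}\label{s:prelim}

From now on $f$ is a classical solution satisfying \eqref{e:hydro} and \eqref{e:energy}, and $\cT=\partial_t+v\cdot\nabla_x$. We abbreviate $f_*=f(v_*)$, $u'=u(v')$, and so on. Replacing $b(\cos\theta)$ by $(b(\cos\theta)+b(-\cos\theta))\one_{\theta\leq\pi/2}$ does not change $Q(f,f)$, so we assume that $b\approx\theta^{-(d-1)-2s}\one_{\theta\leq\pi/2}$. Singular integrals are limits of integrals over $\theta\geq\eps$.

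The next lemma combines the Carleman coordinates $v'=v+h$, $v_*'=v+w$ with the cancellation lemma of \cite{ADVW}.

\begin{lemma}[{\cite[Sections 4 and 5]{Silvestre}}]
For bounded $u\in C^2(\R^d)$ we have $Q(f,u)=Q_1(f,u)+Q_2(f,u)$, where $Q_2(f,u)=c_b\,(f*|\cdot|^\gamma)\,u$ with $c_b>0$ universal, and
\[
Q_1(f,u)(v)=\int_{\R^d}f(v+w)\int_{h\perp w}\big(u(v+h)-u(v)\big)\,k(w,h)\dd h\dd w .
\]
The kernel depends only on $|w|$ and $|h|$, and $k(w,h)\approx|w|^{\gamma+2s}|h|^{-(d-1)-2s}\one_{|h|\leq|w|}$.
\end{lemma}

Since $k$ is even in $h$, on symmetric sets we may replace $u(v+h)-u(v)$ by half of the second difference $u(v+h)+u(v-h)-2u(v)$. We will often use
\begin{equation}\label{e:k}
\int_{h\perp w}\min\Big\{1,\frac{|h|^2}{\delta^2}\Big\}\,k(w,h)\dd h\lesssim|w|^{\gamma+2s}\delta^{-2s},\qquad\delta>0 .
\end{equation}
In particular,
\begin{equation}\label{e:Q1bound}
|Q_1(f,u)(v)|\lesssim\|u\|_{L^\infty}^{1-s}\|D^2u\|_{L^\infty}^s\big(\br v^{\gamma+2s}+K\big).
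\end{equation}
The order of integration is exchanged by the identity, valid for $F\geq0$,
\begin{equation}\label{e:swap}
\int_{\R^d}\int_{h\perp w}F\dd h\dd w=\int_{\R^d}\int_{w\perp h}F\,\frac{|w|}{|h|}\dd w\dd h .
\end{equation}

For $\varphi\in C^\infty_c(\R^d)$, and for $u=f$ or $0\leq u\in C^2_c(\R^d)$, the weak form of $Q$ is
\begin{equation}\label{e:weak}
\begin{split}
\int Q(f,u)\varphi\dd v&=\iint uf_*|v-v_*|^\gamma\Big(\int(\varphi'-\varphi)\,b\dd\sigma\Big)\dd v_*\dd v,\\
\Big|\int(\varphi'-\varphi)\,b\dd\sigma\Big|&\lesssim\|\varphi\|_{C^2}\br{v-v_*}^{2s}.
\end{split}
\end{equation}
The bound follows from Taylor's formula for $\theta\leq\br{v-v_*}^{-1}$. Let $\varphi$ increase to $1$ and use $K\in L^1_{\rm loc}$. This shows that the total mass of $f$ is constant, and that $\int Q(f,u)\dd v=0$ if $0\leq u\in C_c^2$ (note that $Q(f,u)\geq0$ outside the support of $u$).

If $F\in C^2$ is bounded and $u=F_+^3$, then
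\begin{equation}\label{e:chain}
3F_+^2\,Q_1(f,F)=Q_1(f,u)-D,\qquad D(v)\geq\frac1{8\|F_+\|_{L^\infty}^3}\iint f_*'(u'-u)^2|v-v_*|^\gamma b\dd\sigma\dd v_* .
\end{equation}
Indeed, $y^3-x^3-3x^2(y-x)=(y-x)^2(y+2x)\geq(y^3-x^3)^2/(8M^3)$ for $x,y\in[0,M]$, and negative values are handled by taking positive parts.

Finally, we recall two consequences of \eqref{e:hydro}.

\begin{lemma}[{\cite[Lemma 4.6]{Silvestre}, \cite[Corollary 3 and Proposition 2]{ADVW}}]\label{l:core}
There are universal $R_0\geq1$ and $\ell_*,\mu_*>0$ such that, at every $(t,x)$,
\[
\int_{B_{R_0}}f\dd v\geq\frac{m_0}2,\qquad|\{f\geq\ell_*\}\cap B_{R_0}|\geq\mu_* .
\]
Moreover, for $u\in C^2_c(\R^d)$,
\[
\iiint\one_{|v_*|\leq R_0}\,f_*\,(u'-u)^2\,b\dd\sigma\dd v_*\dd v\gtrsim\int_{|\xi|\geq1}|\xi|^{2s}|\hat u(\xi)|^2\dd\xi .
\]
\end{lemma}

\section{Qualitative decay}\label{s:rapid}

The goal of this section is the following statement. Here, and only here, constants may depend on $f$, on time intervals, and on all fixed exponents.

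\begin{proposition}\label{p:rapid}
For every $q>0$ and every compact interval $I\subset(0,T)$, the function $\br v^qf$ is bounded on $I\times\T^d\times\R^d$.
\end{proposition}

\subsection{Integrated moments}
Let $\mm_p(t)=\iint f\br v^p\dd v\dd x$.

\begin{lemma}\label{l:moments}
For every $p>0$ we have $\mm_p\in L^1_{\rm loc}(0,T)$.
\end{lemma}

\begin{proof}
Fix $\alpha>0$ with $\alpha\notin\{1,1+s\}$. Let $0\leq\zeta\leq1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For large $n$, define $\chi$ on $[1,\infty)$ by $\chi(1)=\chi'(1)=0$ and $\chi''(y)=y^{\alpha-2}\zeta(y/n)$. Then $0\leq\chi(y)\lesssim y^{\max\{\alpha,1\}}$, uniformly in $n$.

The function $\varphi(v)=\chi(\br v^2)$ is the sum of a $C_c^\infty$ function, a constant, and a nonnegative multiple of $|v|^2$. Put $y=\br v^2$ and $y_*=\br{v_*}^2$. By \eqref{e:weak}, conservation of mass and \eqref{e:energy}, for $t_1<t_2$,
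\begin{equation}\label{e:test}
\Big[\iint f\varphi\dd v\dd x\Big]_{t_1}^{t_2}\leq\int_{t_1}^{t_2}\!\!\int_{\T^d}\iint_{y\geq y_*}ff_*|v-v_*|^\gamma\Delta\dd v_*\dd v\dd x\dd t,
\end{equation}
where $\Delta=\int(\varphi'+\varphi_*'-\varphi-\varphi_*)\,b\dd\sigma$. We claim that, uniformly in $n$,
\begin{equation}\label{e:povzner}
\Delta\leq-c\,y^\alpha\one_{8y_*\leq y\leq n}+C\,y_*\,y^{\max\{s,\alpha-1\}}\qquad\text{for }y\geq y_* .
\end{equation}

Write $\sigma=\cos\theta\frac{v-v_*}{|v-v_*|}+\sin\theta\,\omega$ with $\omega\perp v-v_*$. Then $\br{v'}^2=Y+Z$ and $\br{v_*'}^2=Y_*-Z$, where
\[
Y=y-\iota,\qquad Y_*=y_*+\iota,\qquad\iota=(y-y_*)\sin^2(\theta/2),\qquad Z=|v-v_*|\sin\theta\;v_*\cdot\omega .
\]
Here $Z$ is odd in $\omega$ and $Z^2\leq\theta^2yy_*$. Also $Y\approx y$ and $Y_*\approx y_*+\theta^2y$. First,
\[
\chi(Y)+\chi(Y_*)-\chi(y)-\chi(y_*)=-\int_0^\iota\int_0^{y-y_*-\iota}\chi''(y_*+r+r')\dd r'\dd r\leq0 .
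\]
This quantity is at most $-cy^\alpha$ when $8y_*\leq y\leq n$ and $\theta\in[\pi/4,\pi/2]$, which gives the negative term in \eqref{e:povzner}. Second, since $|Z|\leq Y$,
\[
\chi(Y+Z)+\chi(Y-Z)-2\chi(Y)\leq\int_{-|Z|}^{|Z|}(|Z|-|r|)(Y+r)^{\alpha-2}\dd r\lesssim Z^2Y^{\alpha-2}.
\]
(If $|Z|>Y/2$, use $|Z|-|r|\leq Y+r$ and $\alpha>0$.) The same holds for $Y_*$. If $\alpha\geq2$, both $Y^{\alpha-2}$ and $Y_*^{\alpha-2}$ are $\lesssim y^{\alpha-2}$, and these terms contribute at most $Cy_*y^{\alpha-1}$ to $\Delta$. If $\alpha<2$, they contribute at most
\[
Cyy_*\int_0^{\pi/2}\theta^{1-2s}(1+\theta^2y)^{\alpha-2}\dd\theta\lesssim y_*\,y^{\max\{s,\alpha-1\}} .
\]
This proves \eqref{e:povzner}.

Insert \eqref{e:povzner} into \eqref{e:test}. In the negative term keep only $|v_*|\leq R_0$, and in the positive term use $\int f_*y_*\dd v_*\leq M_0+E_0$. Letting $n\to\infty$, we find
\begin{equation}\label{e:momentstep}
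\int_{t_1}^{t_2}\mm_{2\alpha+\gamma}\dd t\lesssim1+\mm_{\max\{2\alpha,2\}}(t_1)+\int_{t_1}^{t_2}\mm_{\gamma+\max\{2s,2\alpha-2\}}\dd t .
\end{equation}
Let $p_*$ be the supremum of the $p$ for which $\mm_p\in L^1_{\rm loc}$. We know that $\mm_2,\mm_{\gamma+2s}\in L^1_{\rm loc}$, so taking $\alpha<1$ close to $1$ gives $p_*\geq2+\gamma$. If $p_*<\infty$, choose $\alpha\neq1+s$ with $p_*-\gamma<2\alpha<p_*-(\gamma-2)_+$. Then $\alpha>1$, and the right side of \eqref{e:momentstep} is finite for almost every $t_1$. Since $2\alpha+\gamma>p_*$, this is a contradiction.
\end{proof}

\subsection{A gain of integrability}
The next lemma is an $L^1$ version of H\"ormander's commutator argument \cite{Hormander}. Norms are taken over $\R\times\T^d\times\R^d$.

\begin{lemma}\label{l:hypo}
Let $0\leq u\in C^1_c(\R\times\T^d\times\R^d)$ and $\Theta>0$. Suppose that for all $a\in\R^d$ and $\varphi\in C_c^\infty$,
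\[
\|u\|_{L^1}\leq\Theta,\qquad\|u(t,x,v+a)-u\|_{L^1}\leq\Theta|a|^s,\qquad\Big|\iiint\varphi\,\cT u\Big|\leq\Theta\sup_{t,x}\|\varphi(t,x,\cdot)\|_{C^2}.
\]
Then $|\{u>\lambda\}|\leq C(\Theta/\lambda)^{1+\nu}$ for all $\lambda>0$, where $\nu=s/(5d+3)$ and $C=C(d,s)$.
\end{lemma}

\begin{proof}
Let $u_\tau(t,x,v)=u(t+\tau,x+\tau v,v)$ and $\omega(\delta)=\sup_{|y|\leq\delta}\|u(t,x+y,v)-u\|_{L^1}$. For $\eta\in(0,1]$, let $J$ be convolution in $(x,v)$ with a standard mollifier of width $\eta^4$ in $x$ and $\eta$ in $v$. Let $|\tau|\leq\eta^3$.

If $|\varphi|\leq1$, then $(J\varphi)_{-\tau}$ has $C^2$ norm in $v$ at most $C\eta^{-2}$. Since
\[
\iiint\varphi\,J(u_\tau-u)=\int_0^\tau\iiint(J\varphi)_{-\tau'}\,\cT u\dd\tau',
\]
we get $\|J(u_\tau-u)\|_{L^1}\leq C\Theta\eta$. We also have $\|Ju-u\|_{L^1}\leq\omega(\eta^4)+\Theta\eta^s$ and $\|Ju_\tau-u_\tau\|_{L^1}\leq2\omega(\eta^4)+\Theta\eta^s$. Hence
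\[
\|u_\tau-u\|_{L^1}\leq3\omega(\eta^4)+C\Theta\eta^s .
\]
The translation $x\mapsto x+\tau a$ is the composition of four measure preserving maps: the shift of $v$ by $a$, the free flow for time $\tau$, the shift of $v$ by $-a$, and the free flow for time $-\tau$. Taking $\tau=\eta^3$ and $|a|\leq\Lambda\eta$ with $\Lambda=12^{4/s}$, we obtain
\[
\omega(\Lambda\eta^4)\leq6\,\omega(\eta^4)+C\Theta\eta^s .
\]
The number $H=\sup_{\delta>0}\delta^{-s/4}\omega(\delta)$ is finite because $u\in C_c^1$. The last inequality, together with $\omega\leq2\Theta$, gives $H\leq H/2+C\Theta$. Thus $\omega(\eta^4)\leq C\Theta\eta^s$.

It follows that $\bar u=\eta^{-3}\int_0^{\eta^3}Ju_\tau\dd\tau$ satisfies
\[
\|u-\bar u\|_{L^1}\leq C\Theta\eta^s,\qquad\|\bar u\|_{L^\infty}\leq C\Theta\eta^{-5d-3}.
\]
If $\Theta/\lambda$ is small, choose $\eta$ so that the second bound equals $\lambda/2$, and apply Chebyshev's inequality to $u-\bar u$. Otherwise apply it to $u$.
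\end{proof}

\subsection{Pointwise decay}

\begin{proof}[Proof of Proposition \ref{p:rapid}]
Let $I'\subset(0,T)$ be a compact interval containing $I$ in its interior, and let $M$ be the supremum of $f$ for $t\in I'$. By Jensen's inequality, $K^r\leq M_0^{r-1}\int f\br v^{r(\gamma+2s)}\dd v$. So Lemma \ref{l:moments} gives $K\in L^r(I'\times\T^d)$ for every $r\in[1,\infty)$.

Fix $v_0$ with $V:=|v_0|\geq R_0+2$. All constants below are independent of $v_0$. Let $\Gamma(t,v)=\Gamma_1(t)+\Gamma_2(v-v_0)$, where $\Gamma_1,\Gamma_2\geq0$ are smooth, $\Gamma_1=0$ on $I$, $\Gamma_1=M$ near the endpoints of $I'$, $\Gamma_2(0)=0$, and $\Gamma_2=M$ outside $B_1$. For a level $l\geq0$ and $t\in I'$, set
\[
F=f-\Gamma-l,\qquad u=F_+^3,\qquad\Omega=\{F>0\},\qquad\Theta=V^{\gamma+2s}\iiint_\Omega K .
\]
Then $\Omega\subset I'\times\T^d\times B_1(v_0)$, and $u$ extends by zero to a $C^1_c$ function. Since $K\geq m_0$, we have $|\Omega|\lesssim\Theta$. We check that $u$ satisfies the hypotheses of Lemma \ref{l:hypo} with $C\Theta$ in place of $\Theta$. The first one is clear.

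By \eqref{e:chain},
\[
\cT u=Q(f,u)-D+S,\qquad S=3F_+^2\big(Q_1(f,\Gamma)+Q_2(f,f)-\partial_t\Gamma\big)-Q_2(f,u).
\]
By \eqref{e:Q1bound}, $\|S\|_{L^1}\lesssim\Theta$. Integrating the equation gives $\|D\|_{L^1}\lesssim\Theta$. With \eqref{e:weak}, this yields the third hypothesis.

By \eqref{e:chain} and the pre-postcollisional change of variables,
\[
\int D\dd v\gtrsim\iiint f_*(u'-u)^2|v-v_*|^\gamma b\dd\sigma\dd v_*\dd v .
\]
If $|v_*|\leq R_0$ and $u'\neq u$, then $v$ or $v'$ lies in $B_1(v_0)$. In either case $|v-v_*|\geq1$, because $|v'-v_*|\leq|v-v_*|$. Lemma \ref{l:core} therefore gives $\|u\|^2_{L^2_{t,x}H^s_v}\lesssim\Theta$. By Cauchy--Schwarz,
\[
\|u(t,x,v+a)-u\|_{L^1}\lesssim|\Omega|^{1/2}\,\Theta^{1/2}|a|^s\lesssim\Theta|a|^s,
\]
which is the second hypothesis.

Now take the levels $l_j=V^{-q}(1-2^{-j})$, $j\geq1$, with corresponding $u_j$ and $\Omega_j$. On $\Omega_{j+1}$ we have $u_j>(2^{-j-1}V^{-q})^3$. Choose $r$ with $(1+\nu)(1-1/r)=1+\nu/2$. Lemma \ref{l:hypo} and H\"older's inequality give
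\[
|\Omega_{j+1}|\leq C\big(8^jV^{3q+\gamma+2s}\big)^{1+\nu}|\Omega_j|^{1+\nu/2}.
\]
This recursion forces $|\Omega_j|\to0$ provided $|\Omega_1|\leq cV^{-p}$, for certain $c,p>0$ independent of $v_0$. By Lemma \ref{l:moments} and Chebyshev's inequality, $|\Omega_1|\lesssim V^{-p-1}$. So for large $V$ we get $f\leq\Gamma+V^{-q}$, and in particular $f(t,x,v_0)\leq|v_0|^{-q}$ for $t\in I$.
\end{proof}

\section{Breakthrough argument}\label{s:break}

Let $[t_1,t_2]\subset(0,T)$. Let $g:[t_1,t_2]\times\R^d\to(0,\infty]$ be continuous and bounded below by a positive multiple of a power of $\br v^{-1}$. By Proposition \ref{p:rapid}, $f/g\to0$ uniformly as $|v|\to\infty$. Suppose that $f<g$ at time $t_1$, but not at all later times. Then there is a first \emph{crossing point} $(t,x,v)$ with $t>t_1$:
\[
f(t,x,v)=g(t,v),\qquad f\leq g\quad\text{on }[t_1,t]\times\T^d\times\R^d .
\]
At this point $\nabla_xf=0$. So if $\tilde g\geq g$ agrees with $g$ at $(t,v)$ and is differentiable in time there,
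\begin{equation}\label{e:crossing}
Q(f,f)(t,x,v)=\partial_tf(t,x,v)\geq\partial_t\tilde g(t,v).
\end{equation}
To prove $f<g$ on $[t_1,t_2]$, it is enough to contradict \eqref{e:crossing}.

\section{Estimating $Q(f,f)$}\label{s:Q}

In this section $(t,x)$ is fixed and omitted. We use the universal exponents
\[
a_0=1+\frac{\gamma d}{2s},\qquad\kappa=2(a_0+d+2),\qquad\gamma_0=(\gamma+2s-2)_+,\qquad\gamma_1=\frac{\gamma+\gamma_0}2 .
\]
Note that $\gamma_0<\gamma_1<\gamma$. We call $\psi\in C([0,\infty))\cap C^2((0,\infty))$ \emph{admissible} if it is concave, $\psi(0)=0$, and $y\psi'(y)$ is nonnegative and nondecreasing. Such a function is nondecreasing and subadditive. The main estimate is the following.

\begin{proposition}\label{p:tail}
There are universal $q_0\geq32$ and $c_1>0$ with the following property. Let $\psi$ be admissible, and assume that
\begin{equation}\label{e:param}
q\geq q_0,\qquad R\geq e^q,\qquad0<N\leq R^{a_0},\qquad\psi(A^2R^2)\leq\frac q2,\quad\text{where }A=R^{\kappa/q}.
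\end{equation}
Let $g(z)=N(R/|z|)^qe^{-\psi(|z|^2)}$, and suppose that $f\leq g$ on $\R^d$. Then
\begin{equation}\label{e:K}
K\lesssim R^{\gamma_1}.
\end{equation}
If moreover $f(v)=g(v)$ at a point with $r:=|v|\geq R$, then
\begin{equation}\label{e:tail}
Q(f,f)(v)\leq-c_1\,p^s\,r^\gamma g(v),\qquad\text{where }p=\frac q2+r^2\psi'(r^2).
\end{equation}
\end{proposition}

The proof occupies Sections \ref{ss:M}--\ref{ss:complete}, where its hypotheses are in force. We increase $q_0$ finitely many times.

\subsection{The weighted moment}\label{ss:M}
Define
\[
W(z)=2^{q/2}e^{\psi(|z|^2)},\qquad\cM=\int_{\R^d}f(z)\,W(z)\,\br z^2\br{z/R}^{\gamma+2s}\dd z .
\]

\begin{lemma}\label{l:M}
We have $\cM\lesssim R^{3/2}$, and \eqref{e:K} holds.
\end{lemma}

\begin{proof}
For $q\geq2(d+2+\gamma+2s)$, the choice of $\kappa$ gives
\begin{equation}\label{e:far}
\int_{|z|>AR}N\Big(\frac R{|z|}\Big)^q|z|^2\Big(\frac{|z|}R\Big)^{\gamma+2s}\dd z\lesssim NR^{d+2}A^{-q/2}\leq1 .
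\end{equation}
Use the mass and energy bounds on $|z|\leq AR$, and use $f\leq g$ and \eqref{e:far} outside. This yields
\[
\cM\lesssim2^{q/2}\big(e^{q/2}A^{\gamma+2s}+1\big)\lesssim R\,A^{\gamma+2s},\qquad K\lesssim(AR)^{\gamma_0}+R^{\gamma+2s-2}.
\]
Take $q_0$ so large that $\kappa(\gamma+2s)/q_0\leq1/2$ and $(1+\kappa/q_0)\gamma_0\leq\gamma_1$.
\end{proof}

Now let $v$ be a contact point as in the proposition, and put $\lambda=r/\sqrt p$. By concavity, $\psi'(r^2)\leq\psi(R^2)/R^2\leq q/(2R^2)$. Hence $\lambda^{-2}\leq q/R^2$, and Lemma \ref{l:M} gives
\begin{equation}\label{e:small}
\lambda^{-2}(1+\cM)\lesssim qR^{-1/2}\leq qe^{-q/2}.
\end{equation}

We need two bounds on the barrier, which we view also as a function of the radius. Since $\log g(u)$ is a concave function of $\log|u|^2$, it lies below its tangent at $v$:
\begin{equation}\label{e:tangent}
g(u)\leq g(v)\,(|u|^2/r^2)^{-p},\qquad u\in\R^d .
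\end{equation}
Since $\psi$ is subadditive,
\begin{equation}\label{e:subadd}
g\big(\sqrt{r^2-y}\,\big)\leq2^{q/2}e^{\psi(y)}g(v),\qquad0\leq y\leq r^2/2 .
\end{equation}

In the integral $Q_1(f,f)(v)$ we write $z=v+w$. For $h\perp w$ we have $v\cdot h=z\cdot h$, so
\begin{equation}\label{e:geom}
|v\pm h|^2=r^2\pm2z\cdot h+|h|^2\geq r^2-|z|^2 .
\end{equation}
Let $G(y)=(1+y)^{-p}$. It is decreasing, and $G''\lesssim p^2$ on $[-1/p,1/p]$. If $|z||h|\leq\lambda^2/2$, then $y=2z\cdot h/r^2$ lies in this interval. So \eqref{e:tangent} and \eqref{e:geom} give
\begin{equation}\label{e:taylor}
f(v+h)+f(v-h)-2f(v)\leq g(v)\big(G(y)+G(-y)-2\big)\lesssim g(v)\,\frac{|z|^2|h|^2}{\lambda^4}.
\end{equation}

With a universal $\delta\in(0,1/4]$ chosen below, we split $Q_1(f,f)(v)=\cG+\cE_1+\cE_2+\cE_3$ according to the following regions of $(w,h)$:
\[
\begin{array}{lll}
\cG:&|z|\leq\delta\lambda;&\\[2pt]
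\cE_1:&|z|>\delta\lambda,&|z||h|\leq\lambda^2/2;\\[2pt]
\cE_2:&|z|>\delta\lambda,&|z||h|>\lambda^2/2,\quad|v+h|^2\geq r^2/2;\\[2pt]
\cE_3:&|z|>\delta\lambda,&|z||h|>\lambda^2/2,\quad|v+h|^2<r^2/2.
\end{array}
\]

\subsection{The good term $\cG$}

\begin{lemma}\label{l:G}
If $\delta$ is small and $q_0$ is large, then $\cG\leq-c\,p^sr^\gamma g(v)$.
\end{lemma}

\begin{proof}
Let $|z|\leq\delta\lambda$. Since $p\geq16$, we have $2\lambda\leq r/2\leq|w|\leq2r$. For $|h|\leq4\delta\lambda$, \eqref{e:taylor} applies, and by \eqref{e:k} these $h$ contribute at most $C\delta^2r^{\gamma+2s}\lambda^{-2s}g(v)$ to the inner integral.

For $|h|>4\delta\lambda$ we have $2|z\cdot h|\leq|h|^2/2$, so
\[
f(v+h)\leq g(v)\,G\big(|h|^2/(2r^2)\big)\leq g(v).
\]
If $\lambda\leq|h|\leq2\lambda$, the middle expression is at most $g(v)(1+\frac1{2p})^{-p}\leq\frac23g(v)$. So the region $|h|>4\delta\lambda$ contributes at most $-c\,r^{\gamma+2s}\lambda^{-2s}g(v)$, with $c$ independent of $\delta$.

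Fix $\delta$ so that the negative contribution dominates, and note that $r^{\gamma+2s}\lambda^{-2s}=p^sr^\gamma$. By \eqref{e:small}, $\delta\lambda\geq R_0$ for large $q_0$. Then $\int_{|z|\leq\delta\lambda}f\geq m_0/2$, and the lemma follows.
\end{proof}

\subsection{The error terms $\cE_1$ and $\cE_2$}

\begin{lemma}\label{l:E12}
We have $\cE_1+\cE_2\lesssim\lambda^{-2}\cM\,p^sr^\gamma g(v)$.
\end{lemma}

\begin{proof}
Fix $z$ with $|z|>\delta\lambda$, and let $h_0=\lambda^2/(2|z|)$. In $\cE_1$, the second difference is $\lesssim g(v)|h|^2/h_0^2$ by \eqref{e:taylor}. In $\cE_2$, \eqref{e:geom} gives $|v+h|^2\geq r^2-\min\{|z|^2,r^2/2\}$, so $f(v+h)\leq W(z)g(v)$ by \eqref{e:subadd}. By \eqref{e:k}, the sum of the two inner integrals is at most a constant times
\[
g(v)\,W(z)\,|w|^{\gamma+2s}h_0^{-2s}\lesssim g(v)\,W(z)\,r^{\gamma+2s}\br{z/R}^{\gamma+2s}\lambda^{-2s}\,\frac{|z|^2}{\lambda^2}.
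\]
Multiply by $f(z)$ and integrate.
\end{proof}

\subsection{The error term $\cE_3$ and the convolution $Q_2$}

\begin{lemma}\label{l:E3}
We have $\cE_3+Q_2(f,f)(v)\lesssim(1+\lambda^{-2}\cM)\,r^\gamma g(v)$.
\end{lemma}

\begin{proof}
Let $u=v+h$. In $\cE_3$ we have $|u|^2<r^2/2$, so $|h|\approx r$. Drop the term $-f(v)$, bound $f(v+w)$ by $g(v+w)$, and apply \eqref{e:swap}:
\[
\cE_3\lesssim r^{-d-2s}\int_{|u|^2<r^2/2}f(u)\int_{w\perp h}g(v+w)\,|w|^{\gamma+2s+1}\dd w\dd u .
\]
The vectors $u$ and $v$ have the same projection on $h^\perp$. Hence the distance $r_1$ from the origin to the hyperplane $v+h^\perp$ satisfies $r^2/2<r^2-|u|^2\leq r_1^2\leq r^2$. For $z=v+w$ in this hyperplane, we have $|w|\lesssim|z|$ and
\[
g(z)\leq g(r_1)\,(r_1/|z|)^{q}\leq g(r_1)\,(r_1/|z|)^{d+\gamma+2s+1}.
\]
The inner integral is therefore $\lesssim r^{d+\gamma+2s}g(r_1)\leq r^{d+\gamma+2s}g(\sqrt{r^2-|u|^2})$.

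If $|u|\leq\lambda$, then $g(\sqrt{r^2-|u|^2})\leq(1-1/p)^{-p}g(v)\leq4g(v)$ by \eqref{e:tangent}. If $|u|>\lambda$, it is at most $W(u)|u|^2\lambda^{-2}g(v)$ by \eqref{e:subadd}. This proves the bound on $\cE_3$. For $Q_2$, use
\[
\int f(z)|z-v|^\gamma\dd z\lesssim r^\gamma\Big(M_0+\int_{|z|>r}f(z)\,\frac{|z|^\gamma}{r^\gamma}\dd z\Big)\lesssim r^\gamma(1+r^{-2}\cM)
\]
and $r\geq\lambda$.
\end{proof}

\subsection{Completing the estimate at large velocities}\label{ss:complete}

\begin{proof}[Proof of Proposition \ref{p:tail}]
Lemma \ref{l:M} gives \eqref{e:K}. Lemmas \ref{l:G}--\ref{l:E3} and \eqref{e:small} give
\[
Q(f,f)(v)\leq\big(-c\,p^s+C+Cqe^{-q/2}p^s\big)\,r^\gamma g(v).
\]
Since $p\geq q/2$, this implies \eqref{e:tail} for large $q_0$.
\end{proof}

\subsection{A slowly decaying barrier}
At moderate velocities we use the nonlinear coercivity discovered in \cite{Silvestre}. We keep track of $K$, which is not yet known to be bounded by a universal constant.

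\begin{lemma}\label{l:flat}
There is a universal $N_*$ with the following property. If $N\geq N_*$, $f\leq g:=N\br\cdot^{-1/2}$ on $\R^d$, and $f(v)=g(v)$, then
\[
Q(f,f)(v)\leq\big(CK-cN^{2s/d}\big)\,g(v).
\]
\end{lemma}

\begin{proof}
Write $Q_1(f,f)=Q_1(f,g)-Q_1(f,g-f)$. For $|h|\leq\br v/2$, the second difference of $g$ is $\lesssim g(v)|h|^2\br v^{-2}$. Where $|v+h|\geq\br v$, we have $g(v+h)\leq g(v)$. Since $1/2<d-1$, the integral of $g$ over any hyperplane section of $B_{\br v}$ is $\lesssim\br v^{d-1}g(v)$. Hence the inner integral in $Q_1(f,g)(v)$ is $\lesssim|w|^{\gamma+2s}\br v^{-2s}g(v)$, and
\begin{equation}\label{e:flat1}
Q_1(f,g)(v)+Q_2(f,f)(v)\lesssim(\br v^\gamma+K)\,g(v).
\end{equation}

Remove from the set $\{f\geq\ell_*\}\cap B_{R_0}$ of Lemma \ref{l:core} the ball centered at $v$ of volume $\mu_*/2$. The remaining set $U$ has $|U|\geq\mu_*/2$, and $|w|\approx\br v$ whenever $v+w\in U$. Let $\varrho=C_*N^{-1/d}\br v$, with $C_*$ chosen below. Once $N_*$ is large depending on $C_*$, we have $\varrho\leq\min\{|w|,\br v\}$ for all such $w$. For $|h|\leq\varrho$ it follows that
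\[
g(v+h)\geq\tfrac23g(v),\qquad k(w,h)\gtrsim\br v^{\gamma+2s}\varrho^{-d-2s}|h| .
\]
The set $\mathcal B=\{h:f(v+h)\geq g(v)/3\}$ has measure at most $3M_0\br v^{1/2}/N$. Since $g-f$ is nonnegative and vanishes at $v$,
\[
Q_1(f,g-f)(v)\gtrsim g(v)\br v^{\gamma+2s}\varrho^{-d-2s}\int_{v+w\in U}\int_{h\perp w,\ |h|\leq\varrho,\ h\notin\mathcal B}|h|\dd h\dd w .
\]
Without the restriction $h\notin\mathcal B$, the double integral is $\gtrsim\varrho^d$. By \eqref{e:swap}, the part with $h\in\mathcal B$ is at most
\[
\int_{\mathcal B}\int_{w\perp h}\one_U(v+w)\,|w|\dd w\dd h\lesssim\br v|\mathcal B|\lesssim\frac{\br v^{3/2}}N\leq C_*^{-d}\varrho^d .
\]
Fixing $C_*$ large, we obtain $Q_1(f,g-f)(v)\gtrsim N^{2s/d}\br v^\gamma g(v)$. For large $N_*$ this absorbs the first term on the right of \eqref{e:flat1}.
\end{proof}

\section{Generation of decay and conclusion of the proof}\label{s:proof}

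We first prove a polynomial bound with explicit dependence on $q$.

\begin{proposition}\label{p:poly}
There are universal $C_0,N_0\geq1$ and $q_1\geq q_0$ with the following property. For $q\geq q_1$, set
\[
N(t)=N_0\,t^{-d/2s},\qquad R_q(t)=\Big(\frac{C_0\,q^{1-s}}t\Big)^{1/\gamma}.
\]
Then for all $t\in(0,T)$ with $t\leq e^{-\gamma q}$,
\begin{equation}\label{e:poly}
f(t,x,v)\leq N(t)\min\big\{\br v^{-1/2},\ (R_q(t)/|v|)^q\big\}.
\end{equation}
Moreover,
\begin{equation}\label{e:Kt}
K(t,x)\lesssim t^{-\gamma_1/\gamma},\qquad t\in(0,T),\quad t\leq1 .
\end{equation}
\end{proposition}

\begin{proof}
We choose $C_0$ first, then $N_0\geq N_*$, and then $q_1=\max\{q_0,\log N_0\}$. For $t\leq e^{-\gamma q}$ we have $R_q(t)\geq t^{-1/\gamma}\geq e^q\geq N_0$, and so $N(t)\leq R_q(t)^{a_0}$. Thus \eqref{e:param} holds with $\psi=0$.

It suffices to prove \eqref{e:poly} for $f(\cdot+\eps)$ and let $\eps\to0$. By Proposition \ref{p:rapid}, we may therefore assume that $\br v^qf$ is bounded near $t=0$. The right side $g$ of \eqref{e:poly} is at least $N(t)\br v^{-q}$, so $f<g$ for small $t$. Suppose that there is a first crossing point $(t,x,v)$.

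If the minimum in \eqref{e:poly} is attained there by the second entry, then $|v|\geq R_q(t)$. Proposition \ref{p:tail} with $p=q/2$ gives
\[
Q(f,f)\leq-c_1(q/2)^sR_q(t)^\gamma g=-\frac{c_12^{-s}C_0\,q}t\,g .
\]
The time derivative of $N(t)(R_q(t)/|v|)^q$ is $-(\frac d{2s}+\frac q\gamma)g/t$. For large $C_0$ this contradicts \eqref{e:crossing}.

Otherwise the minimum is attained by the first entry. By \eqref{e:K},
\[
K\lesssim R_q(t)^{\gamma_1}\leq e^{-(\gamma-\gamma_1)q}\,\frac{C_0\,q^{1-s}}t\lesssim\frac1t,
\]
with constants independent of $N_0$. Lemma \ref{l:flat} gives $Q(f,f)\leq(C-cN_0^{2s/d})g/t$. For large $N_0$ this is less than $-\frac d{2s}g/t$, which again contradicts \eqref{e:crossing}. This proves \eqref{e:poly}.

For $t\leq e^{-\gamma q_1}$, \eqref{e:Kt} follows from \eqref{e:poly} and \eqref{e:K} with $q=q_1$. For larger $t$, translate in time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
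Let $t_*=e^{-\gamma q_1}$. It is enough to prove \eqref{e:main} at times $t_0\leq t_*$, since for later times we can apply the estimate at time $t_*$ to a translate of $f$. Fix such a $t_0\in(0,T)$ and put
\[
q=\frac1\gamma\log\frac1{t_0}\geq q_1,\qquad N=N(t_0/2),\qquad R=e\,R_q(t_0/2).
\]
Then $q\approx\log(e/t_0)$, $N\leq R^{a_0}$, and
\begin{equation}\label{e:scales}
R^\gamma\approx\frac{q^{1-s}}{t_0},\qquad e^q\leq R\leq e^{Cq},\qquad qR^{-\rho}\approx\beta(t_0).
\end{equation}
In particular $A=R^{\kappa/q}\lesssim1$. By Proposition \ref{p:poly},
\begin{equation}\label{e:start}
f(t,x,v)\leq e^{-q}N(R/|v|)^q,\qquad t\in[t_0/2,t_0].
\end{equation}

\emph{The barrier.} For a small universal $\eps\in(0,1/4]$ and an arbitrary $P\geq1$, define
\[
\Psi(y)=\eps q\Big(\frac y{R^2}\Big)^{\rho/2},\qquad\tau(t)=\Big(\frac{2t}{t_0}-1\Big)^{1/(1-s)},\qquad\psi(t,y)=\tau(t)\,P\log\Big(1+\frac{\Psi(y)}P\Big).
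\]
On $[t_0/2,t_0]$, let $g(t,v)=N(R/|v|)^qe^{-\psi(t,|v|^2)}$. The parameter $P$ makes $g$ decay only polynomially, so that Section \ref{s:break} applies.

Since $\rho\leq2$, the function $\psi(t,\cdot)$ is concave. Also
\[
y\,\partial_y\psi=\frac\rho2\,\frac{\tau\Psi}{1+\Psi/P}
\]
is nondecreasing in $y$, so $\psi(t,\cdot)$ is admissible. We have $\psi(t,A^2R^2)\leq\eps qA^\rho\leq q/2$ for small $\eps$. Thus \eqref{e:param} holds.

\emph{There is no crossing point.} By \eqref{e:start}, $f<g$ at time $t_0/2$. Also $f<g$ whenever $|v|\leq R$, because $\psi\leq\eps q$ there. So a first crossing point has $r=|v|>R$, and \eqref{e:tail} holds at that point. Write $\Psi=\Psi(r^2)$. We have $\tau'\lesssim\tau^s/t_0$, and $\log(1+y)\lesssim y(1+y)^{-s}$ for $y\geq0$. Hence
\[
-\frac{\partial_tg}g=\tau'P\log\Big(1+\frac\Psi P\Big)\lesssim\frac1{t_0}\Big(\frac{\tau\Psi}{1+\Psi/P}\Big)^s\Psi^{1-s}\lesssim\frac{p^s\,\Psi^{1-s}}{t_0}.
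\]
Since $\rho(1-s)\leq\gamma$ and $r>R$, \eqref{e:scales} gives
\[
\Psi^{1-s}\leq(\eps q)^{1-s}(r/R)^\gamma\lesssim\eps^{1-s}\,t_0\,r^\gamma .
\]
For small $\eps$, independent of $P$, we conclude that $\partial_tg>-c_1p^sr^\gamma g\geq Q(f,f)$. This contradicts \eqref{e:crossing}.

\emph{Conclusion.} We have shown $f\leq g$ at time $t_0$. Letting $P\to\infty$,
\[
f(t_0,x,v)\leq N\exp\big(-\eps q(|v|/R)^\rho\big),\qquad|v|\geq R .
\]
For $|v|\leq R$ we use the bound $f\leq N\br v^{-1/2}$ from \eqref{e:poly}. If $|v|\leq\sqrt R$, then $q(|v|/R)^\rho\leq qe^{-\rho q/2}\lesssim1$. If $\sqrt R\leq|v|\leq R$, then $q(|v|/R)^\rho\leq\log R\leq2\log\br v$. In both cases $\br v^{-1/2}\lesssim\exp(-\frac14q(|v|/R)^\rho)$. By the last relation in \eqref{e:scales}, this proves \eqref{e:main}.

Conversely, if a classical solution satisfies \eqref{e:main}, all its moments are bounded on compact time intervals. Then \eqref{e:weak} extends by truncation to $\varphi=|v|^2$, and the total energy is constant.
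\end{proof}

\section{Lower bounds and optimality}\label{s:lower}

In this section $f$ is as in Theorem \ref{t:lower}, and constants may also depend on $c_0$ and $m$. Fix $t\in(0,T)$ with $t\leq1$. The first lemma measures how long the initial tail survives. It uses an integral comparison principle, as in \cite{GPV}.

\begin{lemma}\label{l:survive}
For $\Lambda\geq t^{-1/\gamma}$,
\[
f(t',x,v)\geq c_0\br\Lambda^{-m}\exp\big(-C(t\Lambda^\gamma)^{1/(1-s)}\big),\qquad0<t'\leq t,\quad|v|\leq\Lambda/2 .
\]
\end{lemma}

\begin{proof}
Let $X=C_1(t\Lambda^\gamma)^{1/(1-s)}$ with $C_1\geq2$. Let $\alpha=X/\Lambda^2$ and $G(v)=e^{-\alpha|v|^2}$. Then
\[
G(v+h)+G(v-h)=2G(v)\,e^{-\alpha|h|^2}\cosh(2\alpha v\cdot h)\geq2G(v)\big(1-\min\{1,\alpha|h|^2\}\big).
\]
By \eqref{e:k} and \eqref{e:Kt}, $Q_1(f,G)\geq-\mu'(t')G$ on $B_\Lambda$, where
\[
\mu(t')=C_2\,\alpha^s\int_0^{t'}\big(\Lambda^{\gamma+2s}+\tau^{-\gamma_1/\gamma}\big)\dd\tau
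\]
and $C_2$ is universal. Since $\gamma_1<\gamma$ and $t\Lambda^{\gamma+2s}\geq1$, we have $\mu(t)\lesssim X^st\Lambda^\gamma=C_1^{s-1}X$. Fix $C_1$ so that $\mu(t)\leq X/4$.

Let $g=c_0\br\Lambda^{-m}(e^{-\mu}G-e^{-X})$. It satisfies $g\leq0$ outside $B_\Lambda$, $g(0)\leq f_{\rm in}$, and $\partial_tg\leq Q_1(f,g)$ in $B_\Lambda$. Because $Q_2(f,f)\geq0$, the function $F=g-f$ satisfies $\cT F\leq Q_1(f,F)$ in $B_\Lambda$. By \eqref{e:chain}, $u=F_+^3$ satisfies $\cT u\leq Q(f,u)$ everywhere. So $\iint u\dd v\dd x$ is nonincreasing. It tends to $0$ as $t'\to0$, hence $f\geq g$. Finally, for $|v|\leq\Lambda/2$ we have $e^{-\mu}G-e^{-X}\geq e^{-X/2}-e^{-X}\geq e^{-X}$.
\end{proof}

The next lemma adapts \cite[Lemma 3.4]{IMSlower} to our range of parameters.

\begin{lemma}\label{l:spread}
Let $t_1\in[t/2,t)$, $\Lambda\geq t^{-1/\gamma}$, $\ell\in(0,1]$ and $\xi\in(0,1/8]$. If $f\geq\ell$ on $[t_1,t]\times\T^d\times B_\Lambda$, then
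\[
f(t',x,v)\geq c\,\xi^{2d+1}\ell^2\,(t'-t_1),\qquad t'\in[t_1,t],\quad|v|\leq\sqrt2(1-2\xi)\Lambda .
\]
\end{lemma}

\begin{proof}
We first claim that, for $\Lambda\leq|v|\leq\sqrt2(1-\xi)\Lambda$,
\begin{equation}\label{e:gain}
\int_{v+w\in B_\Lambda}\int_{h\perp w,\ v+h\in B_\Lambda}k(w,h)\dd h\dd w\gtrsim\xi^{2d-1}\Lambda^{d+\gamma}.
\end{equation}
By scaling, take $\Lambda=1$. Choose $n\perp v$ with $|n|=|v|$, and let $w_0=(n-v)/2$ and $h_0=-(n+v)/2$. These vectors are orthogonal, and $w_0$, $h_0$, $v+w_0$, $v+h_0$ all have length $|v|/\sqrt2\leq1-\xi$. Let $h_1=(1-\xi/2)h_0$. For $w$ within $c\xi$ of $w_0$, we have $v+w\in B_1$, and the hyperplane $w^\perp$ contains a disc of radius $c\xi$ within distance $\xi/8$ of $h_1$. On this disc, $v+h\in B_1$ and $|h|\leq|w|$, so $k\gtrsim1$. This proves \eqref{e:gain}.

Let $0\leq\varphi\leq1$ be smooth, equal to $1$ on $B_{\sqrt2(1-2\xi)\Lambda}$ and supported in $B_{\sqrt2(1-\xi)\Lambda}$, with $|D^2\varphi|\lesssim(\xi\Lambda)^{-2}$. By \eqref{e:Kt}, $K\lesssim1/t\leq\Lambda^\gamma$ on $[t_1,t]$. So \eqref{e:Q1bound} gives $|Q_1(f,\varphi)|\lesssim\xi^{-2}\Lambda^\gamma$ on the support of $\varphi$.

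Let $g=\ell'(t'-t_1)\varphi(v)-\eps$, where $\eps>0$ and $\ell'=c'\xi^{2d+1}\ell^2$ with $c'\leq1/2$. Then $g\leq\ell/2$. If $f>g$ fails, there is a first contact point, and it has $t'>t_1$ and $\Lambda\leq|v|\leq\sqrt2(1-\xi)\Lambda$. At that point, by \eqref{e:gain},
\[
\ell'\geq\partial_tg\geq Q(f,f)\geq Q_1(f,g)+Q_1(f,f-g)\geq-C\ell'\xi^{-2}\Lambda^\gamma+c\,\ell^2\xi^{2d-1}\Lambda^{d+\gamma}.
\]
Since $\Lambda\geq1$, this is false for small $c'$. Let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lower}]
Let $L=\log(e/t)$ and $R=(L^{1-s}/t)^{1/\gamma}$, so that $\beta(t)=LR^{-\rho}$ and $\log R\lesssim L$. We must show that
\begin{equation}\label{e:goal}
-\log f(t,x,v)\lesssim L\,\big(1+(|v|/R)^\rho\big).
\end{equation}
If $\rho=\gamma/(1-s)$, apply Lemma \ref{l:survive} with $\Lambda=2\max\{|v|,R\}$. Since $(t\Lambda^\gamma)^{1/(1-s)}=L(\Lambda/R)^\rho$ and $\log\br\Lambda\lesssim L(\Lambda/R)^\rho$, we get \eqref{e:goal}.

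Now let $\rho=2$. Lemma \ref{l:survive} with $\Lambda=2R$ gives $f\geq\ell_0:=e^{-CL}$ on $(0,t]\times\T^d\times B_R$. Set
\[
t_n=(1-2^{-n-1})\,t,\qquad\xi_n=2^{-n-3},\qquad\Lambda_0=R,\qquad\Lambda_{n+1}=\sqrt2(1-2\xi_n)\Lambda_n .
\]
The sequence $\Lambda_n$ is increasing, and $\Lambda_n\geq2^{n/2}R/2$. By Lemma \ref{l:spread} and induction, $f\geq\ell_n$ on $[t_n,t]\times\T^d\times B_{\Lambda_n}$, where
\[
\ell_{n+1}=c\,t\,2^{-(2d+2)n}\,\ell_n^2 .
\]
Thus $-\log\ell_{n+1}\leq-2\log\ell_n+C(L+n)$, and so $-\log\ell_n\lesssim2^nL$. Given $v$, take the least $n\geq0$ with $2^{n/2}R/2\geq|v|$. Then $2^n\leq1+8|v|^2/R^2$, and \eqref{e:goal} follows.
\end{proof}

\begin{remark}
Theorem \ref{t:lower} applies, for example, to space homogeneous solutions. Let $d=3$ and $\gamma\in(0,2)$, suppose that $\theta^{2+2s}b(\cos\theta)$ has a positive limit as $\theta\to0$, and take $f_{\rm in}=\br v^{-m}$ with $m>7$. There is a weak solution that conserves mass and energy, has entropy at most that of $f_{\rm in}$, and has moments of all orders for $t>0$ \cite{Villani,Wennberg}. By the main theorem of \cite{AMUXY}, it is bounded in the Schwartz class on compact subintervals of $(0,\infty)$. It is therefore a classical solution satisfying \eqref{e:hydro} and \eqref{e:energy}. Moreover,
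\[
\int f(t)\log\frac{f(t)}{f_{\rm in}}\dd v\leq\int(f_{\rm in}-f(t))\log f_{\rm in}\dd v\to0\qquad\text{as }t\to0,
\]
by weak continuity and the energy bound. The Csisz\'ar--Kullback inequality then gives $f(t)\to f_{\rm in}$ in $L^1$.
\end{remark}

\end{document}
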